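\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\R}{\mathbb{R}}
\def\CE{\mathcal{E}}
\def\Sol{\mathop{\mathrm{Sol}}\nolimits}
\def\Form{\mathop{\mathrm{Form}}\nolimits}
\def\Int{\mathop{\mathrm{Int}}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{The $h$-principle for elliptic equations on open manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\thefootnote}{}
\footnotetext{Mathematics Subject Classification. Primary 58J05;
Secondary 53C18, 53C38, 53C42, 57R42.}

\begin{abstract}
Let $M$ be a connected non-compact manifold. Gromov's theorem reduces
any diffeomorphism-invariant differential inequality on $M$ to a
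problem in homotopy theory. Its usual extension to equations requires
solutions to be locally flexible, and for the elliptic equations of
geometry this is ruled out by unique continuation.

We prove that the parametric $h$-principle holds on $M$ for every
invariant determined or underdetermined elliptic equation, of any order
and possibly fully nonlinear. A nonlinear Runge theorem is obtained at
the same time. Among the consequences, the anti-self-dual metrics on an
open oriented four-manifold form a weakly contractible space, and the
minimal immersions of an open manifold into any Riemannian manifold of
higher dimension have the weak homotopy type of the space of all
immersions.
\end{abstract}

\section{Introduction}
Let $\CE$ be a differential relation on a connected non-compact
manifold $M$, invariant under diffeomorphisms. One says that the
{\em parametric $h$-principle} holds if the map
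\[
   \Sol(M,\CE) \longrightarrow \Form(M,\CE)
\]
from solutions to formal solutions is a weak homotopy equivalence.
Gromov proved this for open relations \cite{G1}, and then for locally
integrable microflexible ones \cite{G2,EM}. Elliptic equations generally
fall outside that theory. For example, a deformation of a minimal disc
which is stationary near the boundary can only be a reparametrisation.

It is natural to ask whether the $h$-principle nevertheless holds for
them. There is evidence from particular equations. Runge theorems and
$h$-principles for minimal surfaces in Euclidean space have been
obtained from the Weierstrass representation by Alarc\'on, L\'opez,
Forstneri\v{c} and L\'arusson \cite{AL,AF,FL}. (These also prescribe the
conformal structure, which we do not.) Gluing constructions give
Taubes' existence theorem for anti-self-dual metrics \cite{T}, and the
Runge theorems of Donaldson \cite{D} and Gournay \cite{Go}. To our
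knowledge the general question has remained open.

We answer it for all equations with surjective symbol: {\em every
invariant determined or underdetermined elliptic equation on $M$
satisfies the parametric $h$-principle} (Theorem~\ref{main}). The
obstructions to correcting an approximate solution are the compactly
supported solutions of the adjoint of the linearised equation. We build
the solution along a skeleton of $M$ in such a way that none ever
arises.

When the adjoint has unique continuation, the same construction gives a
Runge theorem (Theorem~\ref{runge}). The final section treats
anti-self-dual metrics, complex surfaces, and minimal and calibrated
submanifolds. As in Gromov's theorem, the metrics and immersions
produced need not be complete.

\section{Elliptic equations and formal solutions} \label{eq}

We begin by fixing notation. Throughout, $M$ is a connected non-compact
smooth $n$-manifold without boundary, and $E\to M$ is a natural fibre
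bundle. Thus diffeomorphisms between open subsets of $M$ lift to $E$,
functorially and smoothly in parameters. We write $V\to E$ for the
vertical tangent bundle. For $r\geq 1$ the jet projection
$J^rE\to J^{r-1}E$ is an affine bundle modelled on $S^rT^*M\otimes V$.
Fix metrics on $M$ and on $V$, and let $\exp$ be the exponential map of
the fibres of $E$.

\begin{definition}
An \ul{equation} of order $r$ is a locally closed smooth submanifold
$\CE\subset J^rE$. It is \ul{invariant} if it is preserved by the lifts
of local diffeomorphisms. (If $M$ is oriented, the
orientation-preserving ones suffice.) A \ul{formal solution} is a
continuous section of $\CE\to M$, and a \ul{solution} is a smooth
section $u$ of $E$ such that $j^ru$ is a formal solution.
\end{definition}

The spaces $\Sol(M,\CE)$ and $\Form(M,\CE)$ carry the compact-open
$C^\infty$ and $C^0$ topologies respectively. A section of $J^rE$ of the
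form $j^ru$ is called {\em holonomic}.

\begin{definition}
Let $N$ be the normal bundle of $\CE$ in $J^rE$. The \ul{symbol} at
$z\in\CE$, for a covector $\xi$ at the base point of $z$, is the map
\[
   \sigma_z(\xi):V\to N_z,\qquad v\mapsto[\xi^r\otimes v].
\]
The equation is \ul{elliptic} if $\sigma_z(\xi)$ is surjective for all
$z\in\CE$ and all $\xi\neq0$.
\end{definition}

The definition covers three situations.
\begin{enumerate}
\item An open relation is elliptic, with $N=0$.
\item A system $P(j^ru)=0$ is elliptic if its linearisation is
determined or underdetermined elliptic at every jet where $P$ vanishes.
\item In particular, an equation for immersions is elliptic if it
becomes a determined elliptic system when the image is written as a
graph.
\end{enumerate}

From now on $\CE$ is elliptic. It is then transverse to the fibres of
$J^rE\to J^{r-1}E$, and so $\CE\to M$ is a submersion. Choose a tubular
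neighbourhood $O$ of $\CE$. This gives an extension of $N$ to $O$, and a
section $P$ of $N$ over $O$ with zero set $\CE$, whose derivative along
$\CE$ is the projection onto the normal bundle. We equip $N$ with a
metric and a connection.

A {\em family} will always be parametrised by a cube $T=[0,1]^m$,
$m\geq0$. It is continuous in the $C^\infty$ topology if it consists of
sections of $E$ or of diffeomorphisms, and in the $C^0$ topology if it
consists of sections of $J^rE$. A property holds {\em near} the sets
$A_t\subset M$ if it holds on a neighbourhood of $\{(t,x):x\in A_t\}$ in
$T\times M$.

\section{Holonomic approximation} \label{ha}

We need the two ingredients of the proof of Gromov's theorem given by
Eliashberg and Mishachev. Neither involves the equation. The first is
the parametric holonomic approximation theorem, in its relative form
\cite[\S3.1]{EM}.

\begin{proposition} \label{hol}
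Let $\Delta\subset M$ be a smoothly embedded closed simplex of dimension
less than $n$, and let $A\subset M$ be compact. Let $F_t$ be a family of
sections of $J^rE$ with $F_t=j^ru_t$ near $A$, and also on the whole of
$M$ for $t$ near $\partial T$. For each $\varepsilon>0$ there is a
family of diffeotopies $h^s_t$ of $M$, $s\in[0,1]$, with
$h^0_t=\mathrm{id}$, and a family of sections $u'_t$ defined near
$A\cup h^1_t(\Delta)$, such that:
\begin{enumerate}
\item $h^1_t(\Delta)$ lies within distance $\varepsilon$ of $\Delta$,
and $j^ru'_t$ lies within distance $\varepsilon$ of $F_t$;
\item $h^s_t=\mathrm{id}$ and $u'_t=u_t$ near $A$, and also for $t$ near
$\partial T$.
\end{enumerate}
\end{proposition}

To obtain this formulation, apply the cited theorem relative to a small
polyhedral neighbourhood of $A\cap\Delta$ in $\Delta$, and cut off the
diffeotopy away from the track of $\Delta$. (A family which is only
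continuous in $t$ is first approximated by a smooth one. One then
restores $u_t$ with a cut-off function chosen in advance.)

The second ingredient is where non-compactness is used. Call
$A\subset M$ {\em admissible} if it is empty, or if it is a compact
domain with smooth boundary and no component of $M\setminus A$ is
relatively compact.

\begin{proposition} \label{comp}
Let $A$ be admissible, and let $K$ be the $(n-1)$-skeleton of a smooth
triangulation of $M$ having $A$ as a subcomplex. For each open
$U\supset A\cup K$ there is an isotopy of embeddings $e_s:M\to M$, fixed
near $A$, with $e_0=\mathrm{id}$ and $e_1(M)\subset U$.
\end{proposition}

This is the standard compression of an open manifold
\cite[\S4.3]{EM}. The complement of $U$ is contained in a union of
balls, one inside each $n$-simplex not in $A$, and these are pushed to
infinity along rays. Admissibility allows the rays to be taken in
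$M\setminus A$.

For an open relation these two results suffice, since a jet close to
$\CE$ lies in $\CE$. For an equation they give only approximate
solutions, which must be corrected.

\section{Compactly supported obstructions} \label{ob}

Let $A\subset M$ be compact and let $u$ be a section defined near $A$.
We say that $u$ {\em satisfies the equation on $A$} if
$j^ru(A)\subset\CE$. No condition is imposed at neighbouring points.

For a $C^r$-small section $v$ of $u^*V$, let $\Phi(v)$ be the result of
parallel transporting $P(j^r\exp_uv)$ back along the paths
$s\mapsto j^r\exp_u(sv)$. Near $A$ this defines a nonlinear differential
operator of order $r$, from $u^*V$ to $(j^ru)^*N$. The section
$\exp_uv$ satisfies the equation exactly where $\Phi(v)=0$. Let
$L=\Phi'(0)$. At points of $A$, the value of $Lv$ is the normal
component of the variation of $j^ru$. It is therefore independent of our
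choices, and the principal symbol of $L$ there is $\sigma$.

\begin{definition}
An \ul{obstruction} for $u$ on $A$ is a smooth section $w$ of
$(j^ru)^*N$, supported in $A$, such that
\[
   \int_M\langle w,Lv\rangle=0\quad\text{for all } v;
\]
equivalently, $L^*w=0$. We call $u$ \ul{unobstructed} on $A$ if zero is
the only obstruction.
\end{definition}

If $w$ is regarded as an $N^*$-valued density, the definition involves
no metrics. For an invariant equation, being unobstructed is thus
preserved by diffeomorphisms. The use of compactly supported solutions
of the adjoint in existence and approximation problems goes back to
Malgrange \cite{Ma}. We need it in the following form. Fix
$0<\alpha<1$.

\begin{lemma} \label{inv}
Let $u_t$ be a family of sections which satisfy the equation on $A$ and
are unobstructed on $A$. Then $A$ has arbitrarily small compact
neighbourhoods $\Omega$ with smooth boundary such that
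\[
  L_tL_t^*:C^{2r,\alpha}_D(\Omega)\to C^\alpha(\Omega)
\]
is an isomorphism for every $t$. Here the subscript $D$ means that all
derivatives of order less than $r$ vanish on $\partial\Omega$.
\end{lemma}

\begin{proof}
On a fixed neighbourhood of $A$, all the $L_t^*$ have injective symbol.
Their weak solutions are therefore smooth. For $w$ supported in a fixed
smaller neighbourhood we have
\[
   \|w\|_{H^r}\leq C\bigl(\|L_t^*w\|_{L^2}+\|w\|_{L^2}\bigr),
\]
with $C$ independent of $t$.

We claim that if $\Omega$ is small enough, no $L_t^*$ has a non-zero
solution supported in $\Omega$. Otherwise there are $t_j\to t$ and $w_j$
with $L^*_{t_j}w_j=0$ and $\|w_j\|_{L^2}=1$, supported within distance
$1/j$ of $A$. By the estimate and Rellich's theorem, a subsequence
converges in $L^2$. The limit is a non-zero obstruction for $u_t$ on
$A$, contrary to hypothesis.

The operator $L_tL_t^*$ is strongly elliptic and formally self-adjoint,
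so its Dirichlet problem is Fredholm of index zero between the stated
spaces (\cite{ADN}, \cite[Chapter~6]{Mo}). If $w$ is in the kernel,
integration by parts gives $L_t^*w=0$. The extension of $w$ by zero lies
in $H^r$ and satisfies the same equation, so it vanishes by the claim.
\end{proof}

We can now pass from a section satisfying the equation on $A$ to a
solution near $A$. The device of making the error small by working close
to $A$ is familiar from the treatment of $\bar\partial$ near totally
real sets by H\"ormander and Wermer \cite{HW}.

\begin{proposition} \label{corr}
Let $u_t$ and $\Omega$ be as in Lemma~\ref{inv}. For all small $\rho>0$
there is a family $u^\rho_t$ of smooth sections over $\Int\Omega$ with
the following properties.
\begin{enumerate}
\item There is a compact neighbourhood of $A$, depending on $\rho$, near
which all the $u^\rho_t$ are solutions and on which they are
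unobstructed.
\item As $\rho\to0$ we have $u^\rho_t\to u_t$ in $C^r$, uniformly in
$t$. On any open subset of $\Int\Omega$ where all the $u_t$ are
solutions, the convergence is in $C^\infty$ on compact sets.
\item If $u_t$ is a solution on $\Omega$ for a given $t$, then
$u^\rho_t=u_t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Psi_t(w)=\Phi_t(L_t^*w)$. This is a $C^1$ map from a neighbourhood
of zero in $C^{2r,\alpha}_D(\Omega)$ to $C^\alpha(\Omega)$. Both it and
its derivative are continuous in $(t,w)$, and $\Psi_t'(0)=L_tL_t^*$ is
invertible. Since $T$ is compact, the inverse function theorem gives a
local inverse of $\Psi_t$ on a ball about $\Phi_t(0)$ of radius
independent of $t$. The inverse is continuous in $t$ and uniformly
Lipschitz.

Choose a smooth $\chi_\rho:M\to[0,1]$, equal to $1$ near $A$ and
supported within distance $\rho$ of $A$, with $|d\chi_\rho|\leq C/\rho$.
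The sections $\Phi_t(0)$ vanish on $A$ and are uniformly Lipschitz.
Hence $\chi_\rho\Phi_t(0)$ is $O(\rho)$ in $C^0$ and $O(1)$ in $C^1$,
and so
\[
   \|\chi_\rho\Phi_t(0)\|_{C^\alpha}=O(\rho^{1-\alpha}).
\]
For small $\rho$ we can therefore solve
\begin{equation} \label{solve}
   \Psi_t(w_t)=(1-\chi_\rho)\Phi_t(0),\qquad
   \|w_t\|_{C^{2r,\alpha}}=O(\rho^{1-\alpha}).
\end{equation}
Set $u^\rho_t=\exp_{u_t}(L_t^*w_t)$. This satisfies the equation
wherever $\chi_\rho=1$, and it tends to $u_t$ in $C^r$. If $\Phi_t(0)=0$
on $\Omega$ then $w_t=0$, which is (3).

Equation (\ref{solve}) is a determined system of order $2r$ with smooth
data. For small $\rho$ it is uniformly elliptic along $w_t$, because its
linearisation is close to $L_tL_t^*$. Difference quotients and interior
Schauder estimates show that $w_t$ is smooth in $\Int\Omega$, with local
bounds on all derivatives which are uniform in $t$. In particular $w_t$
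is continuous in $t$ for the $C^\infty$ topology. On an open set where
the $u_t$ are solutions, the right side of (\ref{solve}) is zero, so the
bounds there are also uniform in $\rho$. Interpolation with the estimate
in (\ref{solve}) gives (2).

Finally, consider the open set $\Int\{\chi_\rho=1\}$. There
$\Phi_t'(L_t^*w_t)$ agrees, up to bundle isomorphisms, with the
linearised operator of the solution $u^\rho_t$. An obstruction for
$u^\rho_t$ on a compact subset of this set thus annihilates the image of
$\Psi_t'(w_t)$. For small $\rho$ that image is all of
$C^\alpha(\Omega)$, so the obstruction is zero. This proves (1).
\end{proof}

\section{The elliptic $h$-principle} \label{hp}

Suppose now that $\CE$ is invariant as well as elliptic. Let $A_0$ be
admissible, and let $F_t$ be a family of formal solutions on $M$. We
assume that $F_t$ is holonomic on $M$ for $t$ near $\partial T$, and
that near $A_0$ it is the jet of a family of solutions unobstructed on
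$A_0$. (For the $h$-principle itself $A_0$ will be empty.) Triangulate
$M$ as in Proposition~\ref{comp}, and list the closed $(n-1)$-simplices
as $\Delta_0,\Delta_1,\dots$.

Starting from $F^0_t=F_t$, we construct compact sets $A_i$ and families
$F^i_t$ of formal solutions on $M$ such that:
\begin{enumerate}
\item[(a)] $A_i\cup\Delta_i\subset\Int A_{i+1}$;
\item[(b)] $F^i_t=j^ru^i_t$ near $A_i$, where the solutions $u^i_t$ are
unobstructed on $A_i$;
\item[(c)] $F^{i+1}_t$ is joined to $F^i_t$ by a homotopy of formal
solutions which is stationary for $t$ near $\partial T$;
\item[(d)] over $A_i$, this homotopy is as small as we wish, and
$u^{i+1}_t$ is as close as we wish to $u^i_t$ in any prescribed $C^k$
norm.
\end{enumerate}
The passage from $i$ to $i+1$ takes three steps.

\paragraph{Step 1}
Apply Proposition~\ref{hol} to $F^i_t$, $A_i$ and $\Delta_i$, with a
small $\varepsilon$. Write $h_t=h^1_t$ and $D_t=h_t(\Delta_i)$. We obtain
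sections $u'_t$ near $A_i\cup D_t$ whose jets are $\varepsilon$-close to
$F^i_t$. The relevant values of $F^i_t$ lie in a compact set
$Q\subset\CE$ which is independent of $\varepsilon$.

\paragraph{Step 2}
We alter $u'_t$ so that it satisfies the equation on $D_t$. Consider
pairs $(z,\xi)$ with $z\in O$ and $\xi$ a unit covector at the base
point of $z$. If $z$ is close to $\CE$, ellipticity says that
\[
    v\mapsto P(z+\xi^r\otimes v),
\]
transported back to $N_z$, is a submersion at $v=0$. Restrict it to the
orthogonal complement of the kernel of its derivative at zero. The
implicit function theorem then gives a smooth $V$-valued function
$v(z,\xi)$, defined on a neighbourhood of the pairs with $z\in\CE$, such
that
\[
   z+\xi^r\otimes v(z,\xi)\in\CE,\qquad
   v(z,\xi)=0\ \text{ for } z\in\CE.
\]
By compactness, $v(z,\xi)$ is defined for all unit $\xi$ once $z$ is
close enough to $Q$, and it tends to zero uniformly as $z$ approaches
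$Q$. It therefore does not matter that we have no control over the
tangent planes of $D_t$.

Choose a function $y$ near $\Delta_i$ which vanishes on $\Delta_i$ and
has $dy\neq0$. Let $y_t$ be $y\circ h_t^{-1}$ divided by the length of
its differential, so that $y_t=0$ and $|dy_t|=1$ on $D_t$. Near $D_t$
put
\[
   u''_t=\exp_{u'_t}\left(\frac{y_t^r}{r!}\,
        v\Bigl(j^ru'_t,\frac{dy_t}{|dy_t|}\Bigr)\right).
\]
On $D_t$ we then have
\[
   j^ru''_t=j^ru'_t+(dy_t)^r\otimes v(j^ru'_t,dy_t)\in\CE.
\]
Wherever $u'_t$ is already a solution, $u''_t=u'_t$. This is the case
near $A_i$ and for $t$ near $\partial T$, so $u''_t$ extends by $u^i_t$
near $A_i$. It satisfies the equation on $A_i\cup D_t$, and on this set
the distance from $j^ru''_t$ to $F^i_t$ tends to zero with
$\varepsilon$.

\paragraph{Step 3}
By invariance, the sections $h_t^*u''_t$ satisfy the equation on the
fixed compact set $A_i\cup\Delta_i$. They are also unobstructed there.
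Indeed, an obstruction is continuous and vanishes outside
$A_i\cup\Delta_i$. Since $\Delta_i$ is nowhere dense, it vanishes
outside $A_i$. Near $A_i$ we have $h_t^*u''_t=u^i_t$, so it is zero by
(b).

Proposition~\ref{corr} now gives solutions $u^{i+1}_t$, defined near a
compact neighbourhood of $A_i\cup\Delta_i$ and unobstructed on it. For
small $\rho$ they are arbitrarily $C^r$-close to $h_t^*u''_t$, and
arbitrarily $C^k$-close to $u^i_t$ on $A_i$. For $t$ near $\partial T$
they agree with the original solutions.

Put $\hat u_t=(h_t^{-1})^*u^{i+1}_t$. If we choose first $\varepsilon$
and then $\rho$ small, $j^r\hat u_t$ is as close as we wish to $F^i_t$
near $A_i\cup D_t$. Since $\CE\to M$ is a submersion and $Q$ is compact,
their values are joined by unique short geodesics in the fibres of
$\CE\to M$. Follow these geodesics, using a cut-off function on
$T\times M$. This deforms $F^i_t$ to a family $G_t$ of formal solutions
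on $M$ which equals $j^r\hat u_t$ near $A_i\cup D_t$. Continue with the
homotopy $(h^s_t)^*G_t$, and set
\[
    F^{i+1}_t=h_t^*G_t.
\]
Taking $A_{i+1}$ to be a small enough compact neighbourhood of
$A_i\cup\Delta_i$ gives (a), (b) and (c). Over $A_i$ the second part of
the homotopy is stationary and the first has length tending to zero with
$\rho$, so (d) holds too.

\medskip

It remains to pass to the limit. Fix a complete Riemannian metric on
$\CE$ and a proper embedding of $E$ in a Euclidean space. By (d) we may
arrange that, over $A_i$, the $i$-th homotopy moves points by less than
$2^{-i}$ and
\[
    \|u^{i+1}_t-u^i_t\|_{C^i(A_i)}<2^{-i}.
\]
The open set $U=\bigcup_i\Int A_i$ contains $A_0\cup K$, and each of its
compact subsets lies in some $A_i$. Over $U$ the $u^i_t$ therefore
converge in $C^\infty$, uniformly in $t$, to a family $u^\infty_t$.
Their jets converge within $\CE$ by completeness, so the $u^\infty_t$
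are solutions. Run the $i$-th homotopy during the time interval
$[1-2^{-i},1-2^{-i-1}]$. The result is a homotopy of formal solutions
over $U$ from $F_t$ to $j^ru^\infty_t$, stationary for $t\in\partial T$.

Let $e_s$ be the isotopy given by Proposition~\ref{comp} for this $U$.
The homotopy $e_s^*F_t$, followed by the pull-back under $e_1$ of the
homotopy just constructed, deforms $F_t$ to the jets of the global
solutions $e_1^*u^\infty_t$. For $t\in\partial T$ it is induced by a
homotopy of solutions.

Now take $A_0=\emptyset$. Any family of formal solutions which is given
on $\partial T$ by a family of solutions can be reparametrised to be
holonomic for $t$ near $\partial T$. We have shown that it can then be
deformed into a family of solutions, through families of the same kind.
As $m$ is arbitrary, we have arrived at our main result.

\begin{theorem} \label{main}
Let $\CE$ be an invariant elliptic equation on a connected non-compact
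manifold $M$. Then
\[
    j^r:\Sol(M,\CE)\longrightarrow\Form(M,\CE)
\]
is a weak homotopy equivalence.
\end{theorem}

\section{Runge approximation}

So far the absence of obstructions has come from the thinness of the
sets $A_i$. To start from a given solution on a domain we need a
different reason for it.

\begin{definition}
An elliptic equation has \ul{unique continuation} if, for every solution
on a connected open set, a solution of $L^*w=0$ which vanishes on a
non-empty open subset vanishes identically.
\end{definition}

\begin{theorem} \label{runge}
Let $\CE$ be an invariant elliptic equation with unique continuation,
and let $A\subset M$ be admissible. Let $F$ be a formal solution on $M$
with $F=j^ru$ near $A$. Then, for every $k$, the solution $u$ can be
approximated in $C^k(A)$ by global solutions whose jets are homotopic to
$F$.
\end{theorem}

\begin{proof}
Each component of $A$ has non-empty boundary. An obstruction on $A$
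vanishes just outside that boundary, and hence vanishes identically. So
\S\ref{hp} applies with $A_0=A$ and $T$ a point. Given $\delta>0$,
property (d) lets us require in addition that
$\|u^{i+1}-u^i\|_{C^k(A)}<2^{-i-1}\delta$. Since $e_1$ is the identity
near $A$, the global solution $e_1^*u^\infty$ is within $\delta$ of $u$
in $C^k(A)$.
\end{proof}

\section{Examples}

In each example $M$ is connected and non-compact, and $A\subset M$ is
admissible.

\subsection{Anti-self-dual metrics}

Let $M$ be an oriented four-manifold, $E$ its bundle of Riemannian
metrics, and $\CE\subset J^2E$ the equation $W^+=0$. Here
$N=S^2_0\Lambda^2_+$. Up to a constant, the adjoint of the symbol is
\[
    w\mapsto w(\xi,\cdot\,,\xi,\cdot\,).
\]
This is injective, since contraction with $\xi\neq0$ maps $\Lambda^2_+$
isomorphically onto $\xi^\perp$. Thus $\CE$ is elliptic. As $W^+$ is
affine in the second derivatives of the metric, $\CE$ is an affine
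bundle over $J^1E$, and so $\CE\to M$ has contractible fibres.

The twistor construction \cite{AHS} shows that an anti-self-dual
conformal structure is real analytic in suitable coordinates. By
conformal invariance we may compute $L^*$ using a local analytic metric.
Solutions of $L^*w=0$ are then analytic, and unique continuation holds.

\begin{theorem}
The space of anti-self-dual metrics on $M$ is non-empty and weakly
contractible. Every anti-self-dual metric defined near $A$ is a
$C^\infty$ limit on $A$ of anti-self-dual metrics on $M$.
\end{theorem}

In contrast to \cite{T}, no connected sums are taken. Non-compactness is
essential, since $S^2\times S^2$ has no anti-self-dual metric.

\subsection{Complex surfaces}

Again let $n=4$. Let $E$ be the bundle of almost complex structures, and
let $\CE\subset J^1E$ be given by the vanishing of the Nijenhuis tensor.
The linearised operator at a solution is
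\[
   \bar\partial:\Lambda^{0,1}\otimes T^{1,0}\to
                \Lambda^{0,2}\otimes T^{1,0},
\]
and the symbol $\mu\mapsto\xi^{0,1}\wedge\mu$ is surjective in complex
dimension two. So $\CE$ is elliptic and is an affine bundle over $E$.
Solutions of the adjoint equation correspond to holomorphic sections of
$\Omega^1\otimes\Omega^2$, and have unique continuation.

\begin{theorem}
The inclusion of the space of complex structures on $M$ in the space of
almost complex structures is a weak homotopy equivalence. An almost
complex structure on $M$ which is integrable near $A$ is a $C^\infty$
limit on $A$ of complex structures on $M$.
\end{theorem}

Surjectivity on $\pi_0$ is due to Landweber and Gromov (see
\cite{La,G2}).

\subsection{Minimal submanifolds}

Let $Y$ be any smooth Riemannian manifold of dimension greater than $n$.
Take $E=M\times Y$, and let $\CE$ consist of the $2$-jets of immersions
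with zero mean curvature. The symbol is $v\mapsto|\xi|^2v^\perp$, which
maps onto the normal space of the immersion. The equation is an affine
bundle over the $1$-jets of immersions. By the Smale--Hirsch theorem
\cite{Hi}, $\Form(M,\CE)$ therefore has the weak homotopy type of the
space of immersions. The adjoint equation is the Jacobi equation, which
has unique continuation by Aronszajn's theorem \cite{Ar}.

\begin{theorem}
The inclusion of the space of minimal immersions $M\to Y$ in the space
of all immersions is a weak homotopy equivalence. An immersion of $M$
which is minimal near $A$ is a $C^\infty$ limit on $A$ of minimal
immersions of $M$ in the same regular homotopy class.
\end{theorem}

The same argument applies to oriented hypersurfaces of a given constant
mean curvature in an oriented $Y$.

\subsection{Associative and Cayley submanifolds}

The last two equations are fully nonlinear. Let $M$ be oriented. Suppose
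either that $n=3$ and $Y$ is a seven-manifold with a $G_2$-structure, or
that $n=4$ and $Y$ is an eight-manifold with a
$\mathrm{Spin}(7)$-structure. Let $\CE$ consist of the $1$-jets of
immersions whose oriented tangent plane is associative, respectively
Cayley \cite{HL}. In both cases $\CE$ has codimension four, and its
symbol on normal vectors is that of a Dirac operator \cite{Mc}. This is
a pointwise statement, so the structure need not be torsion-free.

An oriented orthonormal frame of an associative plane is determined by
its first two vectors, which may be any orthonormal pair. For a Cayley
plane the same holds with three vectors \cite{HL}. Formal solutions
covering a given map $M\to Y$ are thus sections of a bundle whose fibre
is homotopy equivalent to the Stiefel manifold $V_2(\R^7)$, respectively
$V_3(\R^8)$. Both are $4$-connected, while $M$ has the homotopy type of
a complex of dimension at most three. Such sections therefore exist and
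are unique up to homotopy, and Theorem~\ref{main} gives the following.

\begin{theorem}
Every continuous map $M\to Y$ is homotopic to an associative,
respectively Cayley, immersion. Two such immersions which are homotopic
as maps are joined by a path of such immersions.
\end{theorem}

In particular, every connected open oriented four-manifold immerses in
$\R^8$ as a Cayley submanifold.

\end{document}
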